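# ESTIMATION OF VOLATILITY OCCUPATION TIMES AND OTHER NONSMOOTH FUNCTIONALS OF VOLATILITY

Claude

*Autonomous unpublished manuscript*

**Abstract.** The distribution of spot volatility over a fixed period is a basic object of high-frequency statistics. Known bounds for estimating its distribution function, the occupation time, from $n$ prices are no better than $n^{-1/4}$, and the optimal rate has been unknown. This article finds the optimal rate for every compactly supported integral functional of volatility whose test function lies in the Sobolev space $H^{-1}$. The volatility is an Itô semimartingale with a nondegenerate Brownian part; leverage and jumps of finite variation are allowed. The optimal rate is $n^{-3/8}$ for the occupation time and $n^{-1/8}$ for the occupation density. Root-$n$ estimation is possible if and only if the test function has a square integrable derivative. In that case the central limit theorem of Jacod and Rosenbaum, known for three times differentiable functions, holds for a suitable estimator. All the rates are attained by one Fourier density estimator with plugged-in spot estimates.

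**1. Introduction.** The volatility of an asset is not observed, and its summaries must be recovered from prices. This article is devoted to summaries that depend on volatility in a nonsmooth way. Let us begin with the setting.

Following Jacod and Protter [11], suppose that the statistician observes $X_{i/n}$, $i=0,\dots,n$, where the log-price satisfies
$$
dX_t=b_t\,dt+\sqrt{c_t}\,dW^1_t+\text{jumps},\qquad 0\le t\le1, \tag{1.1}
$$
and the spot variance $c_t$ is itself random. The problem is to estimate
$$
S(g):=\int_0^1g(c_t)\,dt. \tag{1.2}
$$
An indicator function gives the *occupation time* $F(x):=\int_0^1 I(c_t\le x)\,dt$. The Dirac mass $\delta_x$ gives the *occupation density* $f(x)$. These are the pathwise counterparts of a distribution function and a density. They describe how long a market stays calm or turbulent, they define quantiles of volatility, and they are used to check volatility models; see [6, 15].

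For smooth $g$ the problem is well understood. Jacod and Rosenbaum [12] obtained a root-$n$ central limit theorem for three times differentiable $g$; see also [14, 18]. Its variance is the efficiency bound of [7, 21].

Much less is known for nonsmooth $g$. Li, Todorov and Tauchen [15] estimated $F$ and $f$ by plugging in local estimates of $c_t$. Their bounds are inherited from the error of these local estimates and are no better than $n^{-1/4}$. A method based on Laplace inversion is studied in [16], and noisy prices are considered in [6]. To the best of my knowledge, no faster rate and no matching lower bound are available, and it has not been known which functionals admit root-$n$ estimation.

The approach taken here comes from a different problem. Efromovich [9] proved that regression residuals may replace unobserved errors in a Fourier density estimator without spoiling its accuracy. His idea is to compare the plug-in estimator with an oracle that sees the hidden variables. The empirical Fourier coefficients are expanded in the errors of the proxies, and on the frequencies that the estimator uses these errors largely average out. Hence the density estimator is more accurate than the size of an individual error suggests.

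We apply this idea with local variance estimates as proxies. The appropriate oracle sees $c_t$ exactly on a grid of mesh $n^{-1/2}$. The new difficulty is that the error of a proxy, $n^{-1/4}$, is as large as the bandwidth, so higher-order terms of the expansion are not small. We show that, up to small errors, they form a telescoping sum plus a martingale.

The outcome is a single formula. With $\mathcal Fg$ denoting the Fourier transform, the optimal rate for estimating $S(g)$ is the square root of
$$
R_n(g):=\int|\mathcal Fg(u)|^2\min\Big(\frac{1+u^2}{n},\frac1{1+u^2}\Big)du. \tag{1.3}
$$
The upper bound holds for a wide class of semimartingales. The lower bound holds for each individual $g$, even in a model whose dynamics are known to the statistician.

Section 2 illustrates (1.3), Section 3 presents the results, and Section 4 discusses them. Appendix A contains the proofs. Appendix B studies the oracle and its stability under the use of proxies.

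**2. Several examples.** Let us first explain (1.3) informally. Because $c$ has a Brownian component, the Fourier coefficient $\int_0^1e^{iuc_t}dt$ has size $1/|u|$. Divide the time interval into $n^{1/2}$ blocks and estimate $c$ on each block with an error of order $n^{-1/4}$. The first-order errors average out to $|u|n^{-1/2}$. The second-order errors change the coefficient by a relative amount $u^2n^{-1/2}$, which again gives $|u|n^{-1/2}$. Thus a coefficient is worth estimating when $|u|\le n^{1/4}$ and should be dropped otherwise.

The following rates are obtained from (1.3) and the decay of $\mathcal Fg$. Here $x>0$, and $\chi$ is a smooth cutoff supported in $(0,\infty)$ and equal to 1 near $x$.

| Test function $g(y)$ | Decay of $\mathcal Fg(u)$ | Optimal rate |
|---|---|---|
| $\delta_x$ (occupation density) | $1$ | $n^{-1/8}$ |
| $I(y\le x)$ (occupation time) | $u^{-1}$ | $n^{-3/8}$ |
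| $\chi(y)(y-x)_+^\nu$, $0<\nu<1/2$ | $u^{-1-\nu}$ | $n^{-(3+2\nu)/8}$ |
| $\chi(y)(y-x)_+^{1/2}$ | $u^{-3/2}$ | $(\ln n/n)^{1/2}$ |
| $\chi(y)(y-x)_+^\nu$, $\nu>1/2$ | $u^{-1-\nu}$ | $n^{-1/2}$ |

The last line includes the kink of a call payoff. More generally, $R_n(g)^{1/2}\le Cn^{-(1+\beta)/4}\|g\|_{H^\beta}$ for $-1\le\beta\le1$.

**3. Optimal estimation of volatility functionals.**

3.1. *Model and assumptions.* A filtered probability space carries a $d$-dimensional Brownian motion $W$ and a Poisson random measure $\mu$ with intensity $dt\,\lambda(dz)$. Consider processes
$$
Y_t=Y_0+\int_0^ta_{t'}\,dt'+\int_0^t\sigma_{t'}\cdot dW_{t'}+\int_0^t\!\!\int\zeta(t',z)\,\mu(dt',dz), \tag{3.1}
$$
with predictable coefficients and locally bounded $a$ and $\sigma$. We call $Y$ *$r$-regular* if there are stopping times $\tau_m\uparrow\infty$ and bounded functions $\gamma_m$ such that $\min(|\zeta(t,z)|,1)\le\gamma_m(z)$ for $t\le\tau_m$ and $\int\gamma_m^r\,d\lambda<\infty$.

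ASSUMPTION A. The log-price (1.1) is $r$-regular for some $r\in(0,1)$. The spot variance $c$ is 1-regular with diffusion coefficient $s_{t-}\in\mathbb R^d$, and the components of $s$ are 1-regular.

ASSUMPTION B. The processes $c_t$ and $|s_t|$ and their left limits are positive.

No restriction is placed on the dependence between price and volatility. The assumptions cover log-normal volatility, the Heston model under the Feller condition, and their usual extensions with jumps of finite variation.

3.2. *Notational convention.* We set $\|g\|_{H^\beta}^2:=(2\pi)^{-1}\int(1+u^2)^\beta|\mathcal Fg(u)|^2du$, and $\|\cdot\|_p$ denotes the $L^p$ norm of a random variable. The letter $C$ denotes constants that do not depend on $n$ or $g$. We fix an even real kernel $\kappa$ whose Fourier transform is smooth, equals 1 on $[-1,1]$ and vanishes outside $[-2,2]$. For any kernel $P$ we write $P_h(x):=h^{-1}P(x/h)$.

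For $g\in H^{-1}$, the variable $S(g)$ is the limit in probability of $S(g_m)$ for Schwartz functions $g_m\to g$ in $H^{-1}$. By Lemmas B1 and B2 the limit exists, and it agrees with (1.2) for integrable $g$. In particular, $f(x):=S(\delta_x)$ is a version of the occupation density.

3.3. *Plugged-in spot estimates.* For a block length $k$ put
$$
\Delta:=k/n,\qquad h:=\Delta^{1/2},\qquad J:=\lfloor n/k\rfloor,\qquad t_j:=j\Delta .
$$
Fix $\varpi$ with $1/(4-2r)<\varpi<1/2$, and let $\alpha:=n^{-\varpi}$ and $\Delta_iX:=X_{i/n}-X_{(i-1)/n}$. The proxies are the usual truncated realized variances (see [17]),
$$
\hat c_j:=\Delta^{-1}\sum_{i=jk+1}^{(j+1)k}(\Delta_iX)^2I(|\Delta_iX|\le\alpha),\qquad 0\le j<J. \tag{3.2}
$$
Unless stated otherwise, $k:=\lceil n^{1/2}\rceil$. The estimators are
$$
\hat f(x):=\Delta\sum_{j<J}\kappa_h(x-\hat c_j),\qquad \hat S(g):=\int g\hat f=\Delta\sum_{j<J}(g*\kappa_h)(\hat c_j). \tag{3.3}
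$$
Thus $\hat f$ inverts a filtered empirical characteristic function of the proxies. We put $\hat F(x):=\int_0^x\hat f$.

3.4. *Main assertions.* The first result is the upper bound.

THEOREM 1. *Let Assumptions A and B hold. There are events $\Omega_m$ with $P(\Omega_m)\to1$ such that, for all $p\ge2$, $n\ge4$ and $g\in H^{-1}$,*
$$
E\{|\hat S(g)-S(g)|^pI(\Omega_m)\}\le C_{m,p}\,R_n(g)^{p/2}. \tag{3.4}
$$
*The events and constants do not depend on $n$ or $g$. In particular, $\hat S(g)-S(g)=O_P(R_n(g)^{1/2})$.*

The second result shows that this rate cannot be improved for any test function.

THEOREM 2. *For every compact interval $\mathcal I\subset(0,\infty)$ there are a continuous model satisfying Assumptions A and B, and constants $c_*>0$ and $n_0$, with the following property. For all $n\ge n_0$, all $g\in H^{-1}$ supported in $\mathcal I$, and all estimators $T_n$,*
$$
P\big(|T_n-S(g)|\ge c_*R_n(g)^{1/2}\big)\ge c_*. \tag{3.5}
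$$
*The estimator may depend on $g$ and on the model.*

3.5. *Optimal rates.* The next two corollaries answer the questions raised in the Introduction.

COROLLARY 1 (Occupation time and density). *Let Assumptions A and B hold. For every $x>0$,*
$$
\hat F(x)-F(x)=O_P(n^{-3/8}),\qquad \hat f(x)-f(x)=O_P(n^{-1/8}).
$$
*There is a model satisfying the assumptions in which no estimator improves either bound to $o_P$. Also, for all $A,\epsilon>0$,*
$$
\sup_{0\le x\le A}|\hat F(x)-F(x)|=O_P(n^{-3/8+\epsilon}),\qquad \int_0^A(\hat f-f)^2=O_P(n^{-1/4}).
$$

COROLLARY 2 (Root-$n$ estimation). *Let $g\in H^{-1}$ have compact support in $(0,\infty)$. Then $S(g)$ can be estimated with error $O_P(n^{-1/2})$ in every model satisfying Assumptions A and B if and only if $g\in H^1$.*

3.6. *The limit distribution in the root-$n$ case.* To remove the asymptotic bias, we treat the lowest frequencies with shorter blocks and the correction of [12]. For a smooth $\varphi$, define
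$$
\hat S^\circ(\varphi):=\Delta\sum_{j<J}\big[\varphi(\hat c_j)-k^{-1}\varphi''(\hat c_j)\hat c_j^2\big],
$$
where all quantities are computed with $k=\lceil n^{2/5}\rceil$. Then put
$$
\varphi_n:=g*\kappa_{1/\ln n},\qquad \tilde S(g):=\hat S^\circ(\varphi_n)+\hat S(g-\varphi_n).
$$

THEOREM 3. *Let Assumptions A and B hold and let $g\in H^1$. Then $n^{1/2}(\tilde S(g)-S(g))$ converges stably in law to a centered mixed normal variable with conditional variance*
$$
\Sigma(g):=2\int_0^1c_t^2\,g'(c_t)^2\,dt. \tag{3.6}
$$

If $g$ has compact support, then $\Sigma(g)=S(g_*)$ for the integrable function $g_*(y)=2y^2g'(y)^2$. Since $R_n(g_*)\to0$, the statistic $\hat S(g_*)$ is consistent for $\Sigma(g)$. This yields confidence intervals when $\Sigma(g)>0$.

**4. Discussion.**

4.1. The variance (3.6) is the expression identified in [7, 21] as the efficiency bound for smooth functionals. It involves only a square integrable first derivative. Corollary 2 and Theorem 3 show that this is exactly the smoothness needed.

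4.2. For a directly observed diffusion with mesh $\Delta$, the rates $\Delta^{3/4}$ for occupation times and $\Delta^{1/4}$ for local times are due to Ngo and Ogawa [19] and Jacod [10]. Sobolev test functions are treated by Altmeyer and Chorowski [2] and Altmeyer [1]. Our results say that $n$ prices are worth $n^{1/2}$ exact observations of volatility. Conditioning on the grid and using Brownian bridges in the lower bound is an idea from that literature. What is added here is that the prices do not reveal the bridges.

4.3. The papers [12, 15] allow more general volatility dynamics, and in particular they do not require $|s_t|>0$. We use that condition in an essential way. If volatility may stay constant at a level arbitrarily close to $x$, then $F(x)$ cannot be estimated uniformly consistently.

4.4. Several questions are not settled here. They include the limit distribution of $\hat F(x)$, the exact factor hidden in $n^\epsilon$ in Corollary 1, microstructure noise, rough volatility and volatility matrices. Theorem B1 is stated for general proxies and may help with the case of noise.

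## APPENDIX A: PROOFS

We use Theorem B1 and Lemma B1 of Appendix B. That appendix relies only on Section A.1.

**A.1. Localization and conventions.** Call a process (3.1) *tame* if $a$ and $\sigma$ are bounded and $|\zeta(t,z)|\le\gamma(z)$, where $\gamma$ is bounded and $\int\gamma\,d\lambda<\infty$.

Fix $m$. Let $\tau$ be the earliest of the following times: the $m$th localizing times of all coefficients, the first exit of $(c,|s|)$ from $[1/m,m]^2$, and the first jump of $(X,c,s)$ larger than $m$. Stop $c$, $s$, and the drift and jumps of $X$ at $\tau$. Suppress a jump at $\tau$ if it is too large or leaves the range; this is a predictable change of $\zeta$. Replace initial values outside the range by constants. Let $X$ continue after $\tau$ with variance $c_\tau$, and put
$$
v_t:=c_t+s_\tau\cdot(W_t-W_{t\wedge\tau}).
$$
Then $X,c,s,v$ are tame, and the jump bound of $X$ satisfies $\int\gamma^r d\lambda<\infty$. The processes $c$ and $|s|$ are bounded and bounded away from zero, and $v$ has diffusion coefficient $s$ at all times.

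On $\Omega_m:=\{\tau>1\}$ nothing has been changed and $v=c$. By Assumption B, $P(\Omega_m)\to1$. We work with the modified processes and allow constants to depend on $m$.

The rest of this section holds for any block length $k$. We write $Y_j:=Y_{t_j}$ and let $\bar Y_j$ be the average of $Y$ over $[t_j,t_{j+1}]$. The symbols $E_j$ and $\|\cdot\|_{p,j}$ denote expectation and norm conditional on $\mathcal F_{t_j}$. For a tame $Y$ and $t$ in the $j$th block,
$$
|E_j(Y_t-Y_j)|+E_j(Y_t-Y_j)^2\le C\Delta. \tag{A.1}
$$
The jump part of $Y_t-Y_j$ is bounded by $\Pi_j:=\int_{t_j}^{t_{j+1}}\!\int\gamma\,d\mu$. This variable is independent of $\mathcal F_{t_j}$ and of the Brownian increments, and $E\Pi_j+E\Pi_j^2\le C\Delta$.

Call a variable $\rho$ *small* if $\rho=\rho'+\rho''$, where
$$
\|\rho'\|_{2,j}\le C\Delta,\qquad \|\rho'\|_{4,j}\le Ch,\qquad |\rho''|\le\Pi,
$$
and $\Pi$ is a function of $\mu$ on the block with $E\Pi+E\Pi^2\le C\Delta$. Suppose that $\xi$ is a function of $\mathcal F_{t_j}$ and the Brownian increments on the block, with $\|\xi\|_{4,j}\le C$. The Cauchy–Schwarz inequality for $\rho'$ and independence for $\rho''$ give
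$$
E_j\{(1+|\xi|)|\rho|\}+E_j\{(1+|\xi|)^2\rho^2\}\le C\Delta. \tag{A.2}
$$
Finally, for $t$ in the $j$th block,
$$
v_t=v_j+h\eta_j(t)+\rho_j(t),\qquad \eta_j(t):=h^{-1}s_j\cdot(W_t-W_{t_j}). \tag{A.3}
$$
The remainder consists of a bounded drift, the integral $\int(s-s_j)\cdot dW$, and jumps. By (A.1) applied to $s$, it is small. So is its block average $\bar\rho_j$.

**A.2. The errors of the proxies.**

LEMMA A1. *For any block length $k$, we have $\hat c_j-\bar c_j=e_j+e_j'+e_j''+e_j'''$, where*
$$
e_j:=c_jk^{-1}\sum_{i=jk+1}^{(j+1)k}\big(n(\Delta_iW^1)^2-1\big)
$$
*and the following hold.*

(i) $E_je_j'=0$, $\|e_j'\|_{2,j}\le Cn^{-1/2}$ *and* $\|e_j'\|_{4,j}\le Ck^{-1/2}$.

(ii) $\|e_j''\|_{4,j}\le Cn^{-1/2}$, *and the bound is $Cn^{-1}$ if $b=0$.*

(iii) $|e_j'''|\le\Pi_j'$, *a function of $\mu$ on the block with* $E\Pi_j'\le C\alpha^{2-r}$ *and* $\operatorname{Var}\Pi_j'\le C\alpha^{4-r}/\Delta$.

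PROOF. On the $i$th sampling interval let $M_t:=\int_{(i-1)/n}^t\sqrt c\,dW^1$, and let $M_t^0$ be the same integral with $c$ replaced by $c_j$. By Itô's formula,
$$
e_j':=\Delta^{-1}\sum_iM_{i/n}^2-\bar c_j-e_j=k^{-1}\sum_i2n\int_{(i-1)/n}^{i/n}\big(M_t\sqrt{c_t}-M_t^0\sqrt{c_j}\big)dW_t^1 .
$$
The summands are martingale differences with bounded fourth moments. By (A.1), $E_j(M_t-M_t^0)^2\le C\Delta/n$. Splitting $c_t-c_j$ into its continuous part and a part bounded by $\Pi_j$ gives $E_j\{(M_t^0)^2(c_t-c_j)^2\}\le C\Delta/n$. Hence each summand has second moment at most $C\Delta$. Since $\Delta/k=1/n$, this proves (i).

Write $\Delta_iX=x_i+y_i$, where $y_i$ is the sum of the jumps. The variable $n(x_i^2-M_{i/n}^2)$ has conditional $L^4$ norm at most $Cn^{-1/2}$, and it vanishes if $b=0$. Considering the cases $|x|\le\alpha/2$ and $|x|>\alpha/2$ shows that
$$
\big|(x+y)^2I(|x+y|\le\alpha)-x^2\big|\le C\alpha\min(|y|,\alpha)+Cx^2I(|x|>\alpha/2).
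$$
All moments of $n^{1/2}x_i$ are bounded and $\varpi<1/2$. Therefore the last term contributes $O(n^{-1})$ in $L^4$, and we include it in $e_j''$ together with the drift term. The first term contributes at most
$$
\Pi_j':=C\alpha\Delta^{-1}\int_{t_j}^{t_{j+1}}\!\!\int\min(\gamma,\alpha)\,d\mu .
$$
The inequality $\int\min(\gamma,\alpha)^ld\lambda\le C\alpha^{l-r}$ for $l=1,2$ proves (iii). $\square$

**A.3. Proof of Theorem 1.** Here $1\le k\Delta\le4$. Define
$$
V_j:=\bar v_j+\hat c_j-\bar c_j,
$$
so that $V_j=\hat c_j$ on $\Omega_m$. By (A.3) and Lemma A1, $V_j=v_j+h\xi_j+\rho_j$, where
$$
\xi_j:=\bar\eta_j+e_j/h,\qquad \rho_j:=\bar\rho_j+e_j'+e_j''+e_j'''.
$$
The choice of $\varpi$ gives $\alpha^{2-r}\le\Delta$ and $\alpha^{4-r}\le\Delta^2$. Thus $\rho_j$ is small, and (A.2) verifies condition (P2) of Theorem B1.

Next,
$$
\bar\eta_j=h^{-1}\int_{t_j}^{t_{j+1}}\Delta^{-1}(t_{j+1}-t)\,s_j\cdot dW_t .
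$$
Splitting by sampling intervals represents $\xi_j$ as a sum of $k$ conditionally independent centered terms with $L^4$ norms at most $Ck^{-1/2}$. The variable $\bar\eta_j$ is odd and $e_j$ is even in the Brownian increments, so they are uncorrelated. The conditional variance of $\xi_j$ is therefore
$$
\omega_j=|s_j|^2/3+2c_j^2/(k\Delta).
$$
Applying (A.1) to $c$ and $s$ verifies (P1). Theorem B1, restricted to $\Omega_m$, now gives (3.4). $\square$

**A.4. Proof of Theorem 2.** Let $\mathcal I'\subset(0,\infty)$ be a compact interval containing $\mathcal I$ in its interior. Choose a smooth function $\phi$ with a positive bounded derivative, which is bounded, bounded away from zero, and equal to the identity on $\mathcal I'$. Let $B$ be a standard Brownian motion independent of $W^1$, and put
$$
c_t:=\phi(B_t),\qquad X_t:=\int_0^t\sqrt c\,dW^1 .
$$
This model satisfies Assumptions A and B.

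It suffices to prove (3.5) for smooth $g$ supported in $\mathcal I'$, with constants independent of $g$. The general case then follows by mollification, with $n$ fixed. For such $g$ we have $S(g)=\int_0^1g(B_t)\,dt$.

*Step 1: resampling.* Let $\mathcal G$ be generated by $B_{t_0},\dots,B_{t_J}$ and the path of $B$ on $[t_J,1]$. Given $\mathcal G$ and the data, let $B'$ be a conditionally independent copy of $B$. Put
$$
D:=\int_0^1[g(B_t)-g(B_t')]\,dt=\sum_{j<J}D_j,
$$
where $D_j$ is the contribution of the $j$th block. For every estimator and every $x>0$,
$$
P(|D|\ge2x)\le2P(|T_n-S(g)|\ge x). \tag{A.4}
$$
Apply Theorem B1 with $v=B$ and $V_j=B_{t_j}$. The resulting oracle statistic is $\mathcal G$-measurable, and $B'$ has the same law as $B$. Hence
$$
ED^4\le CR_n(g)^2. \tag{A.5}
$$
Given $\mathcal G$, the pairs formed by the path and the price increments on different blocks are independent. Given $\mathcal G$ and the data, the $D_j$ are therefore independent and symmetric, and $ED^2=\sum_jED_j^2$.

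*Step 2: the prices do not reveal the bridges.* Fix $j$. Let $\pi$ be the Brownian bridge law of the path $w$ on the block, given $\mathcal G$. Let $p_w$ be the density of the $k$ price increments given $w$, and let $\bar p:=\int p_w\,\pi(dw)$. The pair of resampled paths has density $\int p_wp_{w'}/\bar p$ with respect to $\pi\otimes\pi$.

By the Cauchy–Schwarz inequality,
$$
\int\frac{p_wp_{w'}}{\bar p}\ge\Big(\int\sqrt{p_wp_{w'}}\Big)^2=\prod_{i}\frac1{\cosh(l_i/2)}\ge\exp\big(-Ck\sup|w-w'|^2\big). \tag{A.6}
$$
Here $l_i$ is the log-ratio of the two variances of the $i$th increment. We used $\cosh x\le e^{x^2/2}$ and the Lipschitz property of $\ln\phi$.

Under $\pi\otimes\pi$, after averaging over $\mathcal G$, the two paths can be written as $y+h\beta(t)$ and $y+h\beta'(t)$, $0\le t\le1$. Here $y=B_{t_j}$ is independent of $(\beta,\beta')$, and $\beta,\beta'$ are standard Brownian motions that are conditionally independent given their common endpoint. Let $G_M$ be the event that both stay in $[-M,M]$. Since $kh^2\le4$, the bound (A.6) is at least a constant $c_M>0$ on $G_M$.

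Suppose that $t_j\ge1/2$ and $Mh\le1$. On $G_M$, only starting points $y$ within distance 1 of $\mathcal I'$ contribute, and the density of $y$ is bounded below there. Integration over $y$ and the Plancherel identity give
$$
ED_j^2\ge c_M'\Delta^2\int|\mathcal Fg(u)|^2E\{|Z(hu)|^2I(G_M)\}\,du, \tag{A.7}
$$
where $Z(z):=\int_0^1(e^{iz\beta(t)}-e^{iz\beta'(t)})\,dt$.

*Step 3: one frequency.* We claim that
$$
E|Z(z)|^4\le C\min(z^4,z^{-4}),\qquad E|Z(z)|^2\ge C^{-1}\min(z^2,z^{-2}). \tag{A.8}
$$
The first bound follows from $|Z|\le|z|\sup|\beta-\beta'|$ and from Itô's formula,
$$
\frac{z^2}2\int_0^1e^{iz\beta}dt=1-e^{iz\beta(1)}+iz\int_0^1e^{iz\beta}d\beta .
$$
For the second, $E|Z(z)|^2$ is twice the expected conditional variance of $\int_0^1e^{iz\beta}dt$ given $\beta(1)$. This is continuous in $z$. It is positive for $z\ne0$, because the Brownian bridge has full support. As $z\to0$, we have $z^{-2}E|Z|^2\to1/6$. As $|z|\to\infty$,
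$$
E\Big|\int_0^1e^{iz\beta}dt\Big|^2=2\int_0^1(1-t)e^{-z^2t/2}dt\sim4z^{-2},
$$
while the conditional mean is bounded in modulus by $\int_0^1e^{-z^2t(1-t)/2}dt=O(z^{-2})$. This proves (A.8).

By (A.8) and the Cauchy–Schwarz inequality, we can fix $M$ so that $E\{|Z(z)|^2I(G_M)\}\ge E|Z(z)|^2/2$ for all $z$. Summing (A.7) over the blocks with $t_j\ge1/2$ gives
$$
ED^2\ge C^{-1}R_n^\circ(g),\qquad R_n^\circ(g):=\int|\mathcal Fg(u)|^2\min(u^2/n,u^{-2})\,du .
$$

*Step 4: conclusion.* Since $g$ is supported in $\mathcal I'$, we have $\sup_{|u|\le1}|\mathcal Fg(u)|\le C\|g\|_{H^{-1}}$. Thus a small fixed neighborhood of zero carries at most half of $\|g\|_{H^{-1}}^2$. It follows that $\|g\|_{H^{-1}}^2\le CR_1^\circ(g)\le CnR_n^\circ(g)$, and so
$$
R_n(g)\le C\big(R_n^\circ(g)+n^{-1}\|g\|_{H^{-1}}^2\big)\le CR_n^\circ(g).
$$
Hence $ED^2\ge C^{-1}R_n(g)$. The Paley–Zygmund inequality, (A.5) and (A.4) prove (3.5). $\square$

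**A.5. Proof of Corollaries 1 and 2.** We have $R_n(\delta_x)\asymp n^{-1/4}$, and $R_n(I_{[0,x]})\le Cn^{-3/4}$ uniformly in $0\le x\le A$. Theorem 1 gives the pointwise and integrated bounds.

For the uniform bound, apply (3.4) with a large $p$ on a grid of mesh $1/n$ and use the union bound. Between grid points, use the monotonicity of $F$ and the bound $|\hat f|\le C/h$.

Optimality for $f(x)$ is a case of Theorem 2. For $F(x)$, let $g_1(y):=\chi(y)I(y\le x)$, with $\chi$ as in Section 2. Then $R_n(g_1)\asymp n^{-3/4}$. In the model of Theorem 2, $F(x)-S(g_1)=S(g_2)$ for a smooth compactly supported $g_2$. Theorem 1 estimates $S(g_2)$ at the root-$n$ rate, so the lower bound for $S(g_1)$ applies to $F(x)$.

Finally, $nR_n(g)$ increases to $2\pi\|g\|_{H^1}^2$, finite or not. Corollary 2 follows from Theorems 1 and 2. $\square$

**A.6. Proof of Theorem 3.** Since $\|g-\varphi_n\|_{H^1}\to0$, Theorem 1 gives
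$$
\hat S(g-\varphi_n)-S(g-\varphi_n)=o_P(n^{-1/2}).
$$
It remains to study $\hat S^\circ(\varphi_n)$ for the localized processes. Stable convergence is preserved under an equivalent change of measure. As in [18], Girsanov's theorem therefore allows us to assume $b=0$; the other processes remain tame.

Now $k\asymp n^{2/5}$ and $\Delta\asymp n^{-3/5}$. Write $\varphi=\varphi_n$. This function and its first three derivatives are bounded by $C_g\ln^3n$. As before, we replace the argument $\hat c_j$ of $\varphi$ and $\varphi''$ by $V_j=\bar v_j+\hat c_j-\bar c_j$, which changes nothing on $\Omega_m$.

Let $\doteq$ denote equality up to a term whose $L^1$ norm is $O(n^{-1/2-\epsilon})$ for some $\epsilon>0$, uniformly in $j$. Put $y_j:=v_j+h\bar\eta_j$. Then
$$
\begin{aligned}
\varphi(V_j)&\doteq\varphi(\bar v_j+e_j+e_j')\\
&\doteq\varphi(\bar v_j+e_j)+\varphi'(v_j)e_j'\\
&\doteq\varphi(\bar v_j)+[\varphi(y_j+e_j)-\varphi(y_j)]+\varphi'(v_j)e_j'\\
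&\doteq\Delta^{-1}\!\int_{t_j}^{t_{j+1}}\!\varphi(v_t)\,dt+\varphi'(v_j)(e_j+e_j')+\varphi''(v_j)\big(h\bar\eta_je_j+e_j^2/2\big).
\end{aligned}
$$
Up to logarithmic factors, the errors in the four lines are bounded as follows.

1. The first is $E|e_j''+e_j'''|\le Cn^{-1}+Cn^{-(2-r)\varpi}$, and $(2-r)\varpi>1/2$.
2. The second is $E\{|e_j'|(|\bar v_j-v_j|+|e_j|+|e_j'|)\}\le Cn^{-7/10}$.
3. The third is $E|\bar\rho_je_j|\le C\Delta k^{-1/2}$, by (A.2).
4. The fourth is $E(h|\bar\eta_j|+|e_j|)^3+\sup_tE(v_t-\bar v_j)^2\le Cn^{-3/5}$.

Lemma A1 and (A.1) also give $\|\hat c_j-c_j\|_2+\|V_j-v_j\|_2\le Cn^{-1/5}$. Hence
$$
k^{-1}\varphi''(V_j)\hat c_j^2\doteq k^{-1}\varphi''(v_j)c_j^2 .
$$
The variables $e_j'$ and $h\bar\eta_je_j+e_j^2/2-c_j^2/k$ are conditionally centered and have $L^2$ norms at most $Cn^{-2/5}$. After multiplication by $\Delta$ and summation, they contribute $O_P(n^{-7/10}\ln^3n)$. The interval $[t_J,1]$ contributes $O(\Delta)$. Thus, on $\Omega_m$,
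$$
n^{1/2}\big(\hat S^\circ(\varphi_n)-S(\varphi_n)\big)=N_n(\varphi_n')+o_P(1),\qquad N_n(\psi):=n^{1/2}\Delta\sum_{j<J}\psi(v_j)e_j .
$$

The process $n^{-1/2}\sum_{i\le nt}(n(\Delta_iW^1)^2-1)$ converges stably to $\sqrt2$ times an independent Brownian motion; see [11], Chapter 4. Fix a bounded Lipschitz $\psi$ and approximate $\psi(v_t)c_t$ by adapted step processes. This shows that $N_n(\psi)$ converges stably to a centered mixed normal variable with variance $2\int_0^1\psi(v_t)^2c_t^2\,dt$.

Moreover, orthogonality, (A.1) and Lemma B1 yield
$$
EN_n(\psi)^2\le C\Delta\sum_jE\psi(v_j)^2\le C\|\psi\|_{L^2}^2+Ch\|\psi\|_\infty\|\psi'\|_\infty .
$$
Take $\psi_\delta:=g'*\kappa_\delta$. The last bound gives
$$
\limsup_nE\big(N_n(\varphi_n')-N_n(\psi_\delta)\big)^2\le C\|g'-\psi_\delta\|_{L^2}^2 .
$$
By Lemma B1, the same quantity bounds $E\int_0^1(g'-\psi_\delta)^2(v_t)\,dt$. Letting $\delta\to0$ and then $m\to\infty$ completes the proof. $\square$

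## APPENDIX B: THE GRID ORACLE

In this appendix $v$ is any tame process with diffusion coefficient $s$, where $s$ is tame and $|s|$ is bounded and bounded away from zero. We take $k=\lceil n^{1/2}\rceil$ and write $S_v(g):=\int_0^1g(v_t)\,dt$. The oracle uses (3.3) with the exact values $v_j$. The next theorem covers the oracle, for which $\xi_j=\rho_j=\omega_j=0$, together with its plug-in versions.

THEOREM B1. *Let $V_j=v_j+h\xi_j+\rho_j$ be $\mathcal F_{t_{j+1}}$-measurable, and suppose that the following conditions hold.*

(P1) *Given $\mathcal F_{t_j}$, the variable $\xi_j$ is a sum of $k$ independent centered terms with $L^4$ norms at most $Ck^{-1/2}$. Its conditional variance is $\omega_j$, where $\omega_0,\dots,\omega_J$ is a bounded nonnegative adapted sequence with*
$$
|E_j(\omega_{j+1}-\omega_j)|+E_j(\omega_{j+1}-\omega_j)^2\le C\Delta .
$$

(P2) *The pair $(\xi_j,\rho_j)$ satisfies* (A.2).

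*Then, for all $p\ge2$ and $g\in H^{-1}$,*
$$
\Big\|\Delta\sum_{j<J}(g*\kappa_h)(V_j)-S_v(g)\Big\|_p\le C_pR_n(g)^{1/2}. \tag{B.1}
$$

We use three classical facts.

* The *energy inequality* ([8], Chapter VI). If $A$ is adapted and increasing, $A_{0-}=0$, and $E(A_1-A_{\tau-}\mid\mathcal F_\tau)\le L$ for all stopping times $\tau\le1$, then $EA_1^l\le l!\,L^l$. The same holds in discrete time.
* *Burkholder's inequality* [5]. For martingale differences $d_j$ and $p\ge2$,
$$\Big\|\sum d_j\Big\|_p\le C_p\Big\|\Big(\sum E_jd_j^2\Big)^{1/2}\Big\|_p+C_p\big\|\max|d_j|\big\|_p.$$
* The uncentered Hardy–Littlewood maximal operator $\mathcal M$ is bounded on $L^2$.

The first lemma is an estimate of Krylov's type [13]. The second uses Itô's formula in the manner of Bouleau and Yor [4].

LEMMA B1. *For every Borel $\psi\ge0$ and stopping time $\tau\le1$,*
$$
E\Big(\int_\tau^1\psi(v_t)\,dt\,\Big|\,\mathcal F_\tau\Big)\le C\|\psi\|_{L^1}.
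$$
*Consequently, $\|S_v(\psi)\|_p\le C_p\|\psi\|_{L^1}$.*

PROOF. It suffices to consider continuous $\psi$ with compact support. Take $G$ with $G''=\psi$ and $|G'|\le\|\psi\|_{L^1}$. Itô's formula expresses $\frac12\int_\tau^1\psi(v_t)|s_t|^2dt$ through $G(v_1)-G(v_\tau)$, a drift term, a martingale and a sum of jumps. The martingale is centered. Each other term has conditional mean at most $C\|\psi\|_{L^1}$ in absolute value. The moment bound follows from the energy inequality. $\square$

LEMMA B2. *For Schwartz functions $g$, we have $\|S_v(g)\|_p\le C_p\|g\|_{H^{-1}}$. Hence $S_v$ extends continuously to $H^{-1}$.*

PROOF. Write $g=G-G''$. Then $\|G\|_\infty\le\|G\|_{H^1}=\|g\|_{H^{-1}}$, so only $S_v(G'')$ needs a bound. The process $Y_t:=|s_t|^{-2}$ is tame and bounded. Apply Itô's formula to $Y_tG(v_t)$. The only term containing $G''$ is $S_v(G'')/2$.

The boundary terms are bounded by $C\|G\|_\infty$. The remaining $dt$ and $dW$ integrals have integrands bounded by $C(\|G\|_\infty+|G'(v_t)|)$. By the Burkholder–Davis–Gundy inequality and Lemma B1 with $\psi=G'^2$, their $L^p$ norms are at most $C_p\|G\|_{H^1}$.

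A jump of $Y_tG(v_t)$ is bounded both by $C\|G\|_\infty$ and by $C\gamma(z)[\|G\|_\infty+(\mathcal MG')(v_{t-})]$. By Lemma B1 with $\psi=(\mathcal MG')^2$, the sum of the absolute jumps satisfies the hypothesis of the energy inequality with $L=C\|G\|_{H^1}$. $\square$

PROOF OF THEOREM B1. Put $\varphi:=g*\kappa_h$. Since $h\asymp n^{-1/4}$ and $\Delta\asymp n^{-1/2}$,
$$
\Delta^2\|\varphi\|_{H^1}^2+\|g-\varphi\|_{H^{-1}}^2\le CR_n(g).
$$
By Lemma B2, it remains to prove
$$
\Big\|\Delta\sum_{j<J}\varphi(V_j)-S_v(\varphi)\Big\|_p\le C_p\Delta\|\varphi\|_{H^1}. \tag{B.2}
$$

*Step 1: an envelope.* Following the idea of Peetre's maximal function [20], define
$$
w(x)^2:=\int(\varphi^2+\varphi'^2)(x+hz)\,(1+|z|)^{-2}dz,\qquad \Lambda:=\mathcal Mw .
$$
Then $w\le\Lambda$ and $\|\Lambda\|_{L^2}\le C\|\varphi\|_{H^1}$. The inequality $1+|z|\le(1+|z'|)(1+|z-z'|)$ gives
$$
\Lambda(x+y)\le(1+|y|/h)\Lambda(x). \tag{B.3}
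$$
Let $G=P_h*\varphi$, where $|P(z)|\le C(1+|z|)^{-2}$. The same inequality and the Cauchy–Schwarz inequality give
$$
|G(x+y)|+|G'(x+y)|\le C(1+|y|/h)\,w(x). \tag{B.4}
$$
Integrating the bound for $G'$ in $x$ yields, for all $x,y,\rho$,
$$
|G(x+y+\rho)-G(x+y)|\le C(1+|y|/h)\,|\rho|\,\Lambda(x). \tag{B.5}
$$
The spectrum of $\varphi$ lies in $[-2/h,2/h]$. Hence these bounds apply to $G=\varphi$, and (B.4) also applies to $G=h^2\varphi''$.

For $t$ in the $j$th block, (A.1) and Chebyshev's inequality give $|v_t-v_j|\le Ch$ with conditional probability at least $1/2$. By (B.3), $\Lambda(v_j)^2\le CE_j\Lambda(v_t)^2$. Lemma B1 and the discrete energy inequality then give
$$
\Big\|\Delta\sum_{j<J}\Lambda(v_j)^2\Big\|_p\le C_p\|\varphi\|_{H^1}^2. \tag{B.6}
$$
Write $\Lambda_j:=\Lambda(v_j)$. Call a variable $U$ *negligible on block $j$* if
$$
|E_jU|\le C\Delta\Lambda_j\qquad\text{and}\qquad E_jU^2\le C\Delta\Lambda_j^2 .
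$$

*Step 2: the effect of the proxies.* Put $q_j:=|s_j|^2$ and $\theta_j:=(\omega_j,q_j)$. For $\theta=(\omega,q)$ and a standard normal variable $N$, define
$$
A_\theta(x):=E\varphi(x+h\sqrt\omega N)-\int_0^1E\varphi(x+h\sqrt{tq}\,N)\,dt .
$$
We show that
$$
\varphi(V_j)-\Delta^{-1}\int_{t_j}^{t_{j+1}}\varphi(v_t)\,dt-A_{\theta_j}(v_j)\quad\text{is negligible.} \tag{B.7}
$$
By (B.5), (P2), (A.2) and (A.3), we may replace $V_j$ by $v_j+h\xi_j$ and $v_t$ by $v_j+h\eta_j(t)$ at a negligible cost. After this replacement, (B.5) with $y=0$ shows that each of the first two terms differs from $\varphi(v_j)$ by at most $Ch\Lambda_j$ in conditional $L^2$. It also gives $|A_{\theta_j}(v_j)|\le Ch\Lambda_j$. This proves the second-moment bound.

For the conditional mean, $\eta_j(t)$ is exactly normal with variance $q_j(t-t_j)/\Delta$. Replace the $k$ summands of $\xi_j$, one at a time, by normal variables with the same variances. By Taylor's formula and (B.4) for $h^2\varphi''$, each replacement changes $E_j\varphi(v_j+h\xi_j)$ by at most $Ch^3k^{-3/2}h^{-2}\Lambda_j$. The total change is at most $Chk^{-1/2}\Lambda_j\le C\Delta\Lambda_j$. This proves (B.7).

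*Step 3: the remaining term telescopes.* We use the classical device of solving a Poisson equation; see [3] for its general form. Define
$$
m_\theta(z):=\frac{e^{-\omega z^2/2}-\int_0^1e^{-tqz^2/2}dt}{e^{-qz^2/2}-1}.
$$
The numerator is $z^2$ times a smooth function, and the denominator is $z^2$ times a smooth nonvanishing function. Thus $m_\theta(z)$ is jointly smooth for $\theta$ in a compact rectangle of $[0,\infty)\times(0,\infty)$ that contains all $\theta_j$.

Define $G_\theta$ by $\mathcal FG_\theta(u):=m_\theta(hu)\mathcal F\varphi(u)$. Then
$$
EG_\theta(x+h\sqrt qN)-G_\theta(x)=A_\theta(x). \tag{B.8}
$$
Also $G_\theta=(P_\theta)_h*\varphi$, where $\mathcal FP_\theta(z)=m_\theta(z)\mathcal F\kappa(z/2)$. Therefore (B.4) and (B.5) hold for $G_\theta$ and its first two derivatives in $\theta$, uniformly in $\theta$. Moreover, $\|G_\theta\|_\infty\le C\|\varphi\|_\infty$.

Let $\Gamma_j:=G_{\theta_j}(v_j)$, $\eta:=\eta_j(t_{j+1})$ and $\vartheta:=\theta_{j+1}-\theta_j$. Write
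$$
\begin{aligned}
\Gamma_{j+1}-\Gamma_j={}&[G_{\theta_{j+1}}(v_{j+1})-G_{\theta_{j+1}}(v_j+h\eta)]\\
&+[G_{\theta_{j+1}}(v_j+h\eta)-G_{\theta_j}(v_j+h\eta)]\\
&+[G_{\theta_j}(v_j+h\eta)-G_{\theta_j}(v_j)].
\end{aligned}
$$
The first bracket is negligible by (B.5), (A.2) and (A.3).

By (B.4) and (B.5) for the $\theta$-derivatives, the second bracket equals
$$
\partial_\theta G_{\theta_j}(v_j)\cdot\vartheta+O\big((|\vartheta|^2+h|\eta||\vartheta|)\Lambda_j\big).
$$
The vector $\vartheta$ is bounded, and $|E_j\vartheta|+E_j|\vartheta|^2\le C\Delta$ by (P1) and (A.1). So this bracket is also negligible.

By (B.8), the third bracket has conditional mean $A_{\theta_j}(v_j)$. By (B.5), its conditional second moment is at most $C\Delta\Lambda_j^2$.

Combining these facts with (B.7), we find that
$$
U_j:=\varphi(V_j)-\Delta^{-1}\int_{t_j}^{t_{j+1}}\varphi(v_t)\,dt-(\Gamma_{j+1}-\Gamma_j)
$$
is negligible on block $j$. It is $\mathcal F_{t_{j+1}}$-measurable and bounded by $C\|\varphi\|_\infty$.

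*Step 4: summation.* We have
$$
\Delta\sum_{j<J}\varphi(V_j)-S_v(\varphi)=\Delta\sum_{j<J}U_j+\Delta(\Gamma_J-\Gamma_0)-\int_{t_J}^1\varphi(v_t)\,dt .
$$
The last two terms are bounded by $C\Delta\|\varphi\|_\infty\le C\Delta\|\varphi\|_{H^1}$.

Let $Q:=\Delta\sum_j\Lambda_j^2$. Then $\Delta\sum_j|E_jU_j|\le C\Delta Q^{1/2}$. The martingale $\Delta\sum_j(U_j-E_jU_j)$ has predictable variation at most $C\Delta^2Q$ and increments at most $C\Delta\|\varphi\|_{H^1}$. Burkholder's inequality and (B.6) give (B.2). $\square$
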